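\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{xmpl}[thrm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Abn}{\mathrm{Abn}^{\min}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Accessibility sets and the minimizing Sard conjecture]
{Accessibility sets along abnormal minimizers and the minimizing Sard
conjecture for metabelian distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
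We study the accessibility sets of a sub-Riemannian structure near the
end-point of a strictly abnormal minimizer, in any rank and any corank. Either
the distance decreases like a square root in an open cone of directions, or the
minimizer has a very degenerate lift, which we call flat. For analytic
distributions with enough commuting symmetries we prove that trajectories with
a flat lift, however irregular, only reach a set of codimension at least two.
It follows that the minimizing Sard conjecture holds for every analytic
distribution which is metabelian or, more generally, an abelian extension of a
fat distribution. In a metabelian Lie group, and in particular in a metabelian
Carnot group of any rank and step, abnormal minimizers reach a set of
codimension at least three, and this bound is optimal. In all these spaces the
distance from a point is smooth on an open set of full measure and every sphere
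is countably rectifiable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abnormal trajectories}
Let $M$ be a connected manifold of dimension $n\geq 3$, let $\Delta$ be a
bracket generating distribution of constant rank, and let $g$ be a smooth
metric on $\Delta$ whose sub-Riemannian distance is complete. Choose sections
$X_1,\ldots,X_k$ spanning $\Delta$ such that the length of any $X\in\Delta(q)$
is $\min\{|u| : X=\sum u_iX_i(q)\}$, see \cite[Chapter 3]{ABB}. The
\emph{trajectories} issued from $x_0\in M$ are the solutions of
\begin{equation}\label{system}
\dot\gamma(t)=\sum_{i=1}^k u_i(t)X_i(\gamma(t)),\qquad \gamma(0)=x_0,
\qquad u\in L^2([0,1],\R^k).
\end{equation}
The \emph{end-point mapping} $E:u\mapsto\gamma(1)$ is smooth.

We write $\pi:T^*M\to M$ for the projection, $\Theta$ for the Liouville form,
and $\sigma=d\Theta$. To a vector field $X$ we attach the function
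$h_X(\lambda)=\langle\lambda,X\rangle$ and the field $\vec h_X$ defined by
$\sigma(\cdot,\vec h_X)=dh_X$. Then $\Theta(\vec h_X)=h_X$ and
$\sigma(\vec h_X,\vec h_Y)=h_{[X,Y]}$. We denote by $\Delta^j$ the module
generated by the brackets of length at most $j$ of sections of $\Delta$, and by
$(\Delta^j)^\perp\subset T^*M$ its annihilator.

\begin{dfntn}
An \emph{abnormal lift} of $\gamma$ is a curve $\lambda$ in
$\Delta^\perp\setminus 0$ over $\gamma$ which solves
$\dot\lambda=\sum u_i\vec h_{X_i}(\lambda)$. It is a \emph{Goh lift} if it is
contained in $(\Delta^2)^\perp$. The trajectory is \emph{abnormal} if it has an
abnormal lift. It is \emph{normal} if it is the projection of an integral curve
of the Hamiltonian $\frac12\sum h_{X_i}^2$, and \emph{strictly abnormal} if it
is abnormal and not normal.
\end{dfntn}

The final values $\lambda(1)$ of the abnormal lifts are exactly the nonzero
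covectors annihilating $\im dE(u)$. The codimension of $\im dE(u)$ is the
\emph{corank} of $\gamma$. If $X$ is a section of $\Delta$ and
$\lambda\in\Delta^\perp$, then $\vec h_X(\lambda)$ depends only on the value of
$X$ at $\pi(\lambda)$. Thus abnormal lifts can be computed in any local frame
of $\Delta$. They become Lipschitz after a change of parameter, and for almost
every $t$ they satisfy
\begin{equation}\label{char}
\Theta(\dot\lambda(t))=0,\qquad
\sigma(\dot\lambda(t),w)=0\quad\text{for all }w\in T_{\lambda(t)}\Delta^\perp .
\end{equation}

\subsection{Accessibility sets}
Write $d(y)$ for the distance from $x_0$ to $y$. The accessibility set in time
$T$ with the constraint $|u|\leq1$ is the ball $\{d\leq T\}$. Moreover
$d(y)^2$ is the minimum of $\|u\|_{L^2}^2$ on $E^{-1}(y)$. A trajectory whose
control realizes this minimum is a \emph{minimizer}. It has constant speed, and
it is normal or abnormal. The end-points of the normal trajectories define the
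exponential mapping $\exp:T^*_{x_0}M\to M$.

\begin{dfntn}
We denote by $\Abn(x_0)$ the closed set formed by the end-points of the
abnormal minimizers issued from $x_0$. The \emph{minimizing Sard conjecture}
asserts that it has Lebesgue measure zero, see \cite{RT},
\cite[Problem III]{A14}, \cite{R}.
\end{dfntn}

Away from $\Abn(x_0)$ the spheres are governed by compact families of normal
trajectories, as in Riemannian geometry. Tr\'elat \cite{T} described the
accessibility sets near one point of $\Abn(x_0)$, for a distribution of rank
two and a nondegenerate abnormal trajectory of corank one. We are concerned
with all abnormal minimizers at once, and with how much of the space, and of
each sphere, they can occupy. The difficulty is that they need not be smooth
\cite{CJM}, and are not given by an ordinary differential equation, so that
Sard's theorem cannot be applied to them directly.

\subsection{Distributions with commuting symmetries}
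Assume that $M$ and $\Delta$ are real analytic. By \emph{commuting symmetries}
on an open set $U$ we mean analytic vector fields $A_1,\ldots,A_r$, $r\geq0$,
which are pointwise independent, commute, and whose flows preserve $\Delta$.
Let $\mathfrak a(q)$ be their span at $q$. We consider two assumptions, the
first of which implies the second.
\begin{itemize}
\item[$(H_1)$] Every point has a neighborhood $U$ with commuting symmetries
such that $\Delta(q)+\mathfrak a(q)=T_qM$ for all $q\in U$.
\item[$(H_2)$] Every point has a neighborhood $U$ with commuting symmetries
such that
$$\Delta(q)+[X,\Delta](q)+\mathfrak a(q)=T_qM$$
for all $q\in U$ and all sections $X$ of $\Delta$ with $X(q)\neq0$.
\end{itemize}
Neither assumption involves the metric or bounds the rank, the step or the
corank.

\begin{xmpl}\label{examples}
Assumption $(H_1)$ says that $\Delta$ is locally given by equations
\begin{equation}\label{pfaff}
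dz_j=\omega_j,\qquad j=1,\ldots,n-m,
\end{equation}
where the $\omega_j$ are analytic $1$-forms in the remaining variables
$x\in\R^m$. We call such distributions \emph{metabelian}, see \cite{LPS}. A
left-invariant bracket generating distribution on a Lie group satisfies $(H_1)$
as soon as the group is metabelian, i.e.\ $[\mathfrak g,\mathfrak g]$ is
abelian: take the right-invariant fields generated by
$[\mathfrak g,\mathfrak g]$.

Assumption $(H_2)$ allows $x$ in \eqref{pfaff} to be constrained in addition by
an analytic fat distribution, for instance a contact one. (A distribution $D$
is \emph{fat} if $D+[X,D]$ is the whole tangent space wherever the section $X$
does not vanish.) It also holds in every Carnot group having an abelian ideal
$\mathfrak a\subset[\mathfrak g,\mathfrak g]$ such that
$\mathfrak g/\mathfrak a$ is of Heisenberg type. Such groups need not be
metabelian.
\end{xmpl}

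Our main result, Theorem \ref{main}, is that the minimizing Sard conjecture
holds under $(H_2)$ for every smooth metric. Under $(H_1)$, for analytic
metrics, it gives the optimal dimension of $\Abn(x_0)$.

The proof has two independent parts. In Section \ref{secsmooth} a second-order
analysis of the accessibility sets reduces the conjecture, for any smooth
structure, to minimizers having a \emph{flat} lift (Theorem
\ref{alternative}). In Section \ref{secanalytic} we construct continuous first
integrals along flat lifts and Goh lifts, and use them to bound the set of
their end-points (Theorem \ref{endpoints}). Section \ref{secappl} contains the
main result, a comparison with earlier work, and the consequences for the
distance and the spheres.

\section{End-points of abnormal trajectories}

We first treat the minimizers along which the accessibility set is thick at
second order. We then show that, in the presence of symmetries, the remaining
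ones reach very few points.

\subsection{Smooth sub-Riemannian structures}\label{secsmooth}
No analyticity and no symmetry are assumed in this subsection. For
$\lambda\in(\Delta^2)^\perp$ and a section $X$ of $\Delta$, set
$$W(\lambda,X)=\Span\{\vec h_Y(\lambda),\ \vec h_{[X,Y]}(\lambda)\ :\
Y\text{ a section of }\Delta\}\subset T_\lambda(T^*M).$$
For a function $f$ on $M$ we have $[fX,Y]=f[X,Y]-(Yf)X$, and
$\vec h_{fZ}(\lambda)=f\vec h_Z(\lambda)$ when $Z\in\Delta^2$. Hence
$W(\lambda,X)$ depends only on the value of $X$ at $\pi(\lambda)$, and it is
enough to let $Y$ run through a family spanning $\Delta$.

\begin{dfntn}
A covector $\lambda\in(\Delta^2)^\perp$ is \emph{flat} if $\sigma$ vanishes on
$W(\lambda,X)$ for some $X$ with $X(\pi(\lambda))\neq0$. We denote by $\cF$ the
set of flat covectors. A \emph{flat lift} is an abnormal lift contained in
$\cF$.
\end{dfntn}

Explicitly, a flat covector annihilates all the fields $Y$, $[Y,Y']$,
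$[Y,[X,Y']]$ and $[[X,Y],[X,Y']]$. Since the value of $X$ may be taken in a
compact sphere, $\cF$ is closed, and it is subanalytic when $\Delta$ is
analytic.

The intrinsic second-order derivative associated with an abnormal lift
$\lambda$ is the quadratic form
$$Q_\lambda(v)=\langle\lambda(1),d^2E(u)(v,v)\rangle,\qquad
v\in\cK=\ker dE(u).$$
Let $\Phi_t$ be the flow of $\sum u_i(t)\vec h_{X_i}$, and set
$Z_i(t)=(\Phi_t^{-1})_*\vec h_{X_i}(\lambda(t))\in T_{\lambda(0)}(T^*M)$. We
use the classical formula (see \cite{AS96} or \cite[Chapter 8]{ABB})
\begin{equation}\label{hessian}
Q_\lambda(v)=\int_0^1\!\!\int_0^t\sum_{i,j}K_{ij}(t,s)v_i(t)v_j(s)\,ds\,dt,
\qquad K_{ij}(t,s)=\sigma(Z_j(s),Z_i(t)).
\end{equation}

\begin{lmm}\label{finiterank}
Assume that $\dot\gamma\neq0$ almost everywhere. If $Q_\lambda$ has finite
rank, then $\lambda$ is a flat lift.
\end{lmm}

\begin{proof}
Let $(Vv)(t)=\int_0^tK(t,s)v(s)\,ds$. As $\cK$ has finite codimension in $L^2$,
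the operator $V+V^*$ has finite rank. Since $K(s,t)^T=-K(t,s)$, the operator
$V-V^*$ has kernel $K$ on the whole square $[0,1]^2$, so its rank is at most
$2n$. Therefore $V$ has finite rank $\rho$.

Call $t$ exceptional if there is no neighborhood $I$ of $t$ in $[0,1]$ such
that $K=0$ on $I\times I$. Given $N$ exceptional times, surround them by
disjoint intervals $I_1<\cdots<I_N$. The compression of $V$ to
$\bigoplus L^2(I_j,\R^k)$ is block triangular and its $N$ diagonal blocks are
nonzero. Hence $N\leq\rho$.

Let now $I$ be an interval such that $K=0$ on $I\times I$. The vectors
$Z_i(t)$, $t\in I$, span a subspace on which $\sigma$ vanishes. The relation
$K(t,t)=0$ means that $\lambda(t)\in(\Delta^2)^\perp$. For almost every
$t\in I$ this subspace also contains
$$\dot Z_i(t)=(\Phi_t^{-1})_*\vec h_{[X,X_i]}(\lambda(t)),\qquad
\text{where }X=\sum_ju_j(t)X_j .$$
As $\Phi_t$ is symplectic, $\sigma$ vanishes on $W(\lambda(t),X)$, and
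$X(\gamma(t))=\dot\gamma(t)\neq0$. Thus $\lambda(t)\in\cF$ for almost every
$t\in[0,1]$, and then for every $t$ because $\cF$ is closed.
\end{proof}

\begin{dfntn}
We say that $y$ is a \emph{point of descent} if, in every chart around $y$,
there exist $e\in\R^n\setminus\{0\}$ and $\varepsilon>0$ such that
\begin{equation}\label{descent}
d(y+\tau h)\leq d(y)-\varepsilon\sqrt\tau\qquad\text{whenever }
|h-e|\leq\varepsilon,\ 0\leq\tau\leq\varepsilon .
\end{equation}
\end{dfntn}

\begin{thrm}\label{alternative}
Consider any smooth complete sub-Riemannian structure.
\begin{enumerate}
\item If a strictly abnormal minimizer has no flat lift, then its end-point is
a point of descent.
\item The set of points of descent has Hausdorff dimension at most
$n-\frac12$. Its intersection with any sphere $\{d=T\}$ is contained in
countably many Lipschitz hypersurfaces.
\end{enumerate}
\end{thrm}

\begin{rmrk}
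In \cite{T} the contact of the accessibility set with the abnormal direction is
given by $x_n\sim A_T(x_1-T)^2$. For small $T$, moving by $\tau$ in the
direction $x_n$ therefore saves a time of order $\sqrt{\tau}$. Inequality
\eqref{descent} is the part of this description that survives in arbitrary rank
and corank.
\end{rmrk}

\begin{proof}[Proof of Theorem \ref{alternative}]
(1) Let $u$ be the minimizing control, $y=E(u)$, and let $c\geq1$ be the
corank. We work in a chart around $y$. The minimizer is not constant, so by
Lemma \ref{finiterank} every form $Q_\lambda$ has infinite rank. The linear
form $\langle u,\cdot\rangle_{L^2}$ does not vanish on $\cK$. Indeed, otherwise
it would factor through $dE(u)$, and this is the Lagrange multiplier rule which
characterizes normal trajectories.

The lifts up to scaling form a compact projective space of dimension $c-1$, and
rank is lower semicontinuous. Hence there is a finite dimensional subspace
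$\cK_0\subset\cK$ on which every $Q_\lambda$ has rank at least $c$ and on which
$\langle u,\cdot\rangle$ is not zero. The union over $\lambda$ of the kernels
of $Q_\lambda|_{\cK_0}$ is semialgebraic, of dimension at most
$(c-1)+(\dim\cK_0-c)<\dim\cK_0$. We can thus pick $v\in\cK_0$ outside this
union with $\langle u,v\rangle<0$. The linear map
$$(w,w')\in\cK_0\times L^2\ \longmapsto\ d^2E(u)(v,w)+dE(u)w'\in\R^n$$
is then onto, since no nonzero covector annihilates its image. (This is the
$2$-regularity condition of Avakov \cite{Av}.) Let $\xi\mapsto(w_\xi,w'_\xi)$
be a linear right inverse, and set
$$u_{s,\xi}=u+s(v+w_\xi)+s^2w'_\xi,\qquad
G_s(\xi)=\frac{E(u_{s,\xi})-y}{s^2}.$$
As $s\to0$, the maps $G_s$ converge in $C^1$ on bounded sets to
$$G_0(\xi)=e_0+\xi+\tfrac12d^2E(u)(w_\xi,w_\xi),\qquad
e_0=\tfrac12d^2E(u)(v,v).$$
Choose $\delta,\kappa>0$ such that $\|dG_0(\xi)-\mathrm{Id}\|\leq\frac14$ and
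$\langle u,v+w_\xi\rangle\leq-\kappa$ for $|\xi|\leq\delta$. For all small
$s>0$, the inverse function theorem shows that $G_s(\{|\xi|\leq\delta\})$
contains the ball of center $e_0$ and radius $\delta/4$. Moreover
$\|u_{s,\xi}\|^2\leq\|u\|^2-\kappa s$. Consequently
$d(y+s^2h)^2\leq d(y)^2-\kappa s$ for all $h$ in this ball. This gives
\eqref{descent}, with $e$ any nonzero interior point of the ball.

(2) We may take $e$ and $\varepsilon$ rational in \eqref{descent}, and use a
countable atlas. After a linear change of coordinates, it suffices to consider
the set $A$ of points of a closed coordinate cube of diameter at most
$\varepsilon$ at which \eqref{descent} holds with a given $\varepsilon$ and
with $e=(0,\ldots,0,1)$.

Divide the cube into small cubes of side $\rho$, arranged in $O(\rho^{1-n})$
vertical columns. Let $C=\sqrt n/\varepsilon$. If $y,y'\in A$ lie in the same
column and $y'_n-y_n\geq C\rho$, then \eqref{descent} yields
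$d(y')\leq d(y)-\varepsilon\sqrt{C\rho}$. If $N$ cubes of a column meet $A$, we
can choose in this column at least $N/(C+2)$ points of $A$ whose successive
heights differ by at least $C\rho$. Since $d$ is bounded on the cube,
$N=O(\rho^{-1/2})$. Thus $A$ is covered by $O(\rho^{-(n-1/2)})$ cubes of side
$\rho$, which proves the bound on the dimension.

Finally, if $y,y'\in A$ and $d(y)=d(y')$, then \eqref{descent} forces
$\varepsilon|y'_n-y_n|\leq|\bar y'-\bar y|$, where
$\bar y=(y_1,\ldots,y_{n-1})$. So $A\cap\{d=T\}$ lies in a Lipschitz graph.
\end{proof}

\subsection{Analytic distributions with symmetries}\label{secanalytic}
From now on $M$ and $\Delta$ are analytic. The metric plays no role in this
subsection. We say that a set is \emph{thin of codimension $p$} if it is
contained in a countable union of analytic submanifolds of codimension at least
$p$.

\begin{thrm}\label{endpoints}
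Assume $(H_1)$ and set $\cC=(\Delta^2)^\perp$, or assume $(H_2)$ and set
$\cC=\cF$. Let $\Sigma\subset M\times M$ be the set of pairs joined by a
trajectory which has an abnormal lift contained in $\cC$, and let
$\Sigma(x_0)=\{y:(x_0,y)\in\Sigma\}$. Then:
\begin{enumerate}
\item $\Sigma$ is thin of codimension $3$ in $M\times M$;
\item $\Sigma(x_0)$ is thin of codimension $2$ in $M$ for every $x_0$, and of
codimension $3$ for almost every $x_0$.
\end{enumerate}
\end{thrm}

\begin{rmrk}
For the distribution \eqref{pfaff}, a trajectory has a Goh lift if and only if
there is a constant $\theta\neq0$ such that $x(t)$ stays in the zero set of the
$2$-form $\sum\theta_jd\omega_j$. This is an analytic set, which may be singular
and of large dimension, and $x(t)$ is an arbitrary curve in it. The theorem
therefore deals with infinite dimensional families of curves, which may cross
the singularities at uncountably many times. In rank two every abnormal lift of
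a nonconstant trajectory is a Goh lift, so that under $(H_1)$ the theorem covers
all abnormal trajectories.
\end{rmrk}

The idea of the proof is that the initial and final covectors of these lifts
satisfy the same differential relation as those of a smooth finite dimensional
family of abnormal lifts. We first formalize this relation.

\subsubsection{Isotropic relations}

\begin{lmm}\label{analytic}
Let $N$ be an analytic manifold.
\begin{enumerate}
\item The common zero set of any family of analytic functions on $N$ is a
countable union of analytic submanifolds.
\item If $f:N\to N'$ is analytic, then $N$ is a countable union of analytic
submanifolds, each mapped by $f$ submersively onto an analytic submanifold of
$N'$.
\end{enumerate}
\end{lmm}

\begin{proof}
Both statements are local, and we argue by induction on $\dim N$. The zeros of
an analytic function $\varphi\not\equiv0$ on a connected chart are covered by
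the countably many hypersurfaces
$\{\partial^\alpha\varphi=0,\ d\partial^\alpha\varphi\neq0\}$. Restricting the
family to these hypersurfaces proves (1). For (2), apply the constant rank
theorem where the rank of $f$ is maximal. The other points are zeros of a minor
which is not identically zero, hence they are covered by countably many
hypersurfaces.
\end{proof}

Let $\Theta_0,\Theta_1$ be the Liouville forms of the two factors of
$T^*M\times T^*M$.

\begin{dfntn}
A subset of $T^*M\times T^*M$ is an \emph{isotropic relation} if it is
contained in a countable union of analytic submanifolds on each of which
$\Theta_1-\Theta_0$ vanishes.
\end{dfntn}

By Lemma \ref{analytic}(2), the image of an analytic map $f$ such that
$f^*(\Theta_1-\Theta_0)=0$ is an isotropic relation.

\begin{lmm}\label{relations}
Countable unions and compositions of isotropic relations are isotropic. If
$R\subset(\Delta^\perp\setminus0)^2$ is an isotropic relation, then its
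projection $\Sigma$ to $M\times M$ has properties (1) and (2) of Theorem
\ref{endpoints}.
\end{lmm}

\begin{proof}
The case of unions is clear. Let $N,N'$ be analytic submanifolds on which
$\Theta_1-\Theta_0$ vanishes. The set of
$((\lambda_0,\lambda_1),(\lambda_1',\lambda_2))\in N\times N'$ with
$\lambda_1=\lambda_1'$ is a countable union of analytic submanifolds. On each
of them the pull-backs of $\Theta$ by $\lambda_0,\lambda_1,\lambda_2$ coincide.
Their images by $(\lambda_0,\lambda_2)$ are isotropic relations, which proves
the claim on compositions.

Let us estimate the dimension. By Lemma \ref{analytic}, $\Sigma$ is covered by
countably many analytic submanifolds $N\subset M\times M$, each having an
analytic section $(\lambda_0,\lambda_1):N\to(\Delta^\perp\setminus0)^2$ along
which $\Theta_1-\Theta_0=0$. For $\lambda\in\Delta^\perp\setminus0$, let
$j(\lambda)$ be the largest $j$ such that $\lambda\in(\Delta^j)^\perp$. It is
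finite because $\Delta$ is bracket generating, and it is upper semicontinuous.
Near a point of $N$ where $j(\lambda_0)+j(\lambda_1)$ is minimal, both terms
are therefore constant, say equal to $j_0$ and $j_1$. For $i=0,1$ choose a
section $Y_i$ of $\Delta$ and a field $Y'_i\in\Delta^{j_i}$ such that
$\langle\lambda_i,[Y_i,Y'_i]\rangle\neq0$ at this point. The four equations
$$h_{Y_i}(\lambda_i)=h_{Y'_i}(\lambda_i)=0,\qquad i=0,1,$$
define locally a submanifold of dimension $4n-4$ which is symplectic for
$d(\Theta_1-\Theta_0)$. It contains the manifold formed by the points
$(s\lambda_0,s\lambda_1)$, with $s$ close to $1$ and $(\lambda_0,\lambda_1)$ in
the section. The latter has dimension $\dim N+1$, and $\Theta_1-\Theta_0$
vanishes on it. Hence $\dim N+1\leq2n-2$, which is property (1).

By Sard's theorem, almost every $x_0$ is a regular value of the first projection
of each of the manifolds $N$. For such a point, $\Sigma(x_0)$ is thin of
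codimension $3$.

For an arbitrary $x_0$, add the analytic condition $\pi(\lambda_0)=x_0$, which
implies $\Theta_0=0$. Then $\Sigma(x_0)$ is covered by countably many analytic
submanifolds $N\subset M$ with a section $\lambda_1:N\to\Delta^\perp\setminus0$
along which $\Theta=0$. The preceding argument, in $T^*M$ and with two
equations, gives $\dim N+1\leq n-1$.
\end{proof}

\subsubsection{First integrals along abnormal lifts}
We need four standard facts of subanalytic geometry. In them, subanalytic sets
and graphs are bounded and subanalytic in the whole Euclidean space.
\emph{Definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$,
which contains these sets. Let $\theta:\R^N\to\R^r$ be the projection on the
first $r$ coordinates.

\begin{itemize}
\item[$(S_1)$] \emph{Triviality and triangulation} \cite[Section 4]{DM}. If
$\cZ\subset\R^N$ is compact and subanalytic, then $\theta(\cZ)$ is a finite
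disjoint union of subanalytic sets $P$, for each of which there are a finite
simplicial complex $\mathcal T$ and a subanalytic homeomorphism
$\phi:P\times|\mathcal T|\to\cZ\cap\theta^{-1}(P)$ with $\theta(\phi(a,b))=a$.
\item[$(S_2)$] \emph{Integrals with parameters} \cite{CLR,CM}. The paths of a
subanalytic family of continuous paths have uniformly bounded length. The
integral of a polynomial $1$-form along them is a definable function of the
parameter.
\item[$(S_3)$] \emph{Stokes' formula} holds for polynomial forms and continuous
subanalytic maps $[0,1]^2\to\R^N$ (apply \cite{Paw} to the graph).
\item[$(S_4)$] \emph{Stratification} \cite[4.8 and Section 5]{DM}. Every
definable set has a finite Whitney stratification into definable analytic
cells.
\end{itemize}
Recall that $\theta$ maps an analytic cell submersively onto an analytic cell,
that some of the ambient coordinates form a global chart of a given cell, and
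that a cell contained in the graph of a function is the graph of an analytic
function over a cell. Of the Whitney conditions we only use condition (a): if
points of a stratum $S'$ converge to a point of a stratum $S$, then every
tangent vector to $S$ at the limit is a limit of tangent vectors to $S'$ at
these points.

The next proposition is the main step.

\begin{prpstn}\label{integrals}
Let $\cZ\subset\Delta^\perp$ be a compact subanalytic set contained in a
canonical chart of $T^*M$, and let $\theta=(\theta_1,\ldots,\theta_r)$ be some
of the canonical coordinates. Assume that $\sigma$ vanishes on every analytic
submanifold contained in a fiber $\cZ_a=\cZ\cap\theta^{-1}(a)$. Then the pairs
$(\lambda(0),\lambda(1))$, where $\lambda$ is an abnormal lift contained in one
of the fibers, form an isotropic relation.
\end{prpstn}

\begin{proof}
We order the coordinates so that $\theta$ comes first. The form $\Theta$ is
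polynomial in the chart.

\medskip
\emph{Step 1: a primitive of $\Theta$ on the fibers.}
Fix $P$, $\mathcal T$, $\phi$ as in $(S_1)$. For a vertex $v$ of $\mathcal T$,
let $O=\phi(P\times\mathrm{St}(v))$, where $\mathrm{St}(v)$ is the open star of
$v$. These finitely many sets form a relatively open cover of
$\cZ\cap\theta^{-1}(P)$. For $\xi=\phi(a,b)\in O$, set
$$c_\xi(t)=\phi(a,(1-t)v+tb),\quad 0\leq t\leq1,\qquad
H(\xi)=\int_{c_\xi}\Theta .$$
By $(S_2)$ the function $H$ is definable. It is continuous on $O$, because the
paths $c_\xi$ have bounded length and depend continuously on $\xi$ for uniform
convergence.

Let $\beta$ be a subanalytic path in $O\cap\cZ_a$. The map
$(s,t)\mapsto c_{\beta(s)}(t)$ takes its values in $\cZ_a$ and is constant for
$t=0$. The pull-back of $\sigma$ vanishes wherever this map is analytic: where
its rank is two, its image is locally an analytic surface in $\cZ_a$. Hence
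$(S_3)$ gives
\begin{equation}\label{primitive}
H(\beta(1))-H(\beta(0))=\int_\beta\Theta .
\end{equation}

\medskip
\emph{Step 2: stratification over the parameters.}
We subdivide $P$ into finitely many definable pieces, and restrict $\phi$, $O$
and $H$ accordingly, so that the following holds. The set $P$ is open in an
analytic cell. Each $O$ is a finite disjoint union of analytic submanifolds
$S$, called strata, such that $H|_S$ is analytic, $\theta:S\to P$ is a
submersion, and the graphs of the functions $H|_S$ satisfy condition (a).

To obtain this, assume that $P$ is a cell and apply $(S_4)$ to the graph of
$H$, for each vertex. Let $P_0$ be the closure in $P$ of the union of those
cells $\theta(S)$ which have dimension less than $\dim P$. The required
properties hold over $P\setminus P_0$. Since $\dim P_0<\dim P$, we conclude by
induction on the dimension.

After renumbering, $\theta_1,\ldots,\theta_p$ are global coordinates on $P$. By
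\eqref{primitive}, applied to short analytic arcs, the form $dH-\Theta$ vanishes
on the fibers of $\theta:S\to P$. Hence there are unique functions
$\Psi_1,\ldots,\Psi_p$ on $O$, analytic on each stratum, such that on each
stratum
\begin{equation}\label{normalform}
\Theta=dH-\sum_{i=1}^p\Psi_i\,d\theta_i,\qquad\text{and thus}\qquad
\sigma=\sum_{i=1}^pd\theta_i\wedge d\Psi_i .
\end{equation}

\medskip
\emph{Step 3: the functions $\Psi_i$ are continuous on $O$.}
Let $\xi_l\to\xi\in S$. We may assume that all the $\xi_l$ lie in one stratum
$S'$. Choose $w^1,\ldots,w^p\in T_\xi S$ with $d\theta_i(w^j)=\delta_{ij}$. As
$H$ is continuous, $(\xi_l,H(\xi_l))$ tends to $(\xi,H(\xi))$. Condition (a)
for the graphs provides vectors $w^j_l\in T_{\xi_l}S'$ such that $w^j_l\to w^j$
and $dH(w^j_l)\to dH(w^j)$. Therefore
$$\sum_i\Psi_i(\xi_l)\,d\theta_i(w^j_l)=(dH-\Theta)(w^j_l)\ \longrightarrow\
(dH-\Theta)(w^j)=\Psi_j(\xi).$$
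The matrix $(d\theta_i(w_l^j))$ tends to the identity, so
$\Psi_j(\xi_l)\to\Psi_j(\xi)$.

\medskip
\emph{Step 4: $H$ and the $\Psi_i$ are constant along every abnormal lift
$\lambda:I\to O\cap\cZ_a$.}
We may assume that $\lambda$ is Lipschitz. Let $f$ be one of the functions
$H,\Psi_1,\ldots,\Psi_p$. Each stratum $S$ is a countable union of compact sets
$B$, near each of which $f|_S$ is the restriction of a smooth compactly
supported function $\tilde f$ on $\R^{2n}$. Set $I_B=\lambda^{-1}(B)$.

Almost every $t\in I_B$ is not isolated in $I_B$ and is a point where
$\dot\lambda$ exists and \eqref{char} holds. At such a time $\dot\lambda(t)$ is
tangent to $S$, and $d\theta_i(\dot\lambda)=0$. Since $S\subset\Delta^\perp$,
formulas \eqref{char} and \eqref{normalform} give
$$0=\Theta(\dot\lambda)=dH(\dot\lambda),\qquad
0=\sigma(\dot\lambda,w)=-\sum_id\Psi_i(\dot\lambda)\,d\theta_i(w)
\quad\text{for all }w\in T_{\lambda(t)}S .$$
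The forms $d\theta_1,\ldots,d\theta_p$ are independent on $S$, so
$d\Psi_i(\dot\lambda)=0$. Thus the Lipschitz function $\tilde f\circ\lambda$
has zero derivative almost everywhere on $I_B$, and $f(\lambda(I_B))$ has
measure zero in $\R$. Taking the union over $B$ and $S$, we find that
$f(\lambda(I))$ has measure zero. But $f\circ\lambda$ is continuous by Steps 1
and 3, so its image is an interval. Hence it is constant.

\medskip
\emph{Step 5: conclusion.}
Let $R_O$ be the set of pairs of points of $O$ at which $(\theta,H,\Psi)$ takes
the same value. For two strata $S,S'$, the set $R_O\cap(S\times S')$ is a
countable union of analytic submanifolds by Lemma \ref{analytic}, and
$\Theta_1-\Theta_0$ vanishes on them by \eqref{normalform}. So $R_O$ is an
isotropic relation. By compactness of $[0,1]$, an abnormal lift contained in a
fiber splits into finitely many arcs, each contained in one of the sets $O$. By
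Step 4, $(\lambda(0),\lambda(1))$ belongs to a finite composition of relations
$R_O$. There are countably many such compositions, and Lemma \ref{relations}
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoints}]
Near any point of $M$, choose analytic coordinates $(x,z)$ such that
$A_j=\partial/\partial z_j$, and an analytic frame $Y_1,\ldots,Y_m$ of $\Delta$
whose coefficients do not depend on $z$. The functions $\theta_j=h_{A_j}$ are
canonical coordinates. They are constant along abnormal lifts, because
$[A_j,Y_i]=0$.

We claim that $\sigma$ vanishes on any submanifold $N\subset\cC$ on which
$\theta$ is constant. Let $\lambda\in N$. In the case $(H_1)$, let $W$ be the
span of the vectors $\vec h_{Y_i}(\lambda)$. In the case $(H_2)$, let
$W=W(\lambda,X)$, where $X$ is a nonzero linear combination of the $Y_i$, with
constant coefficients, given by the definition of $\cF$. In both cases $\sigma$
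vanishes on $W$. Since the $A_j$ commute with each other and with all the fields
$Y_i$ and $[X,Y_i]$, it also vanishes on
$$L=W+\Span\{\vec h_{A_1}(\lambda),\ldots,\vec h_{A_r}(\lambda)\}.$$
Assumption $(H_1)$, respectively $(H_2)$, says that
$\pi_*L=T_{\pi(\lambda)}M$. Hence $\dim L\geq n$, and $L$ is Lagrangian. Now
the functions $h_{Y_i}$, $h_{[X,Y_i]}$, $h_{A_j}$ are constant on $N$, because
$\cC\subset(\Delta^2)^\perp$. So $T_\lambda N$ is $\sigma$-orthogonal to $L$,
that is, $T_\lambda N\subset L$. This proves the claim.

Proposition \ref{integrals} thus applies to the intersection of $\cC$ with any
closed ball contained in such a canonical chart. The interiors of countably
many of these balls cover $T^*M$. An abnormal lift contained in $\cC$ splits
into finitely many arcs, each contained in one ball, hence in one fiber of the
corresponding map $\theta$. By Lemma \ref{relations}, the pairs
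$(\lambda(0),\lambda(1))$ of all these lifts form an isotropic relation, and
its projection $\Sigma$ has the stated properties.
\end{proof}

\section{Application: the minimizing Sard conjecture}\label{secappl}

Let us first recall what is known. The set $\Abn(x_0)$ is always nowhere dense,
by the work of Agrachev \cite{A09} and of Rifford and Tr\'elat \cite{RT}. It has
measure zero when there is no strictly abnormal minimizer, as happens for
distributions of step two and for medium-fat ones \cite{AS99}. Rifford \cite{R}
proved the conjecture when almost every point is reached by a minimizer whose
Goh lifts span a space of dimension at most one. His proof rests on the behavior
of the distance along lines, through the Denjoy--Young--Saks theorem, and
Theorem \ref{alternative}(2) is an argument of the same kind. Theorem
\ref{alternative} puts no bound on the number of Goh lifts.

For analytic distributions, the end-points of all abnormal trajectories are
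controlled in dimension three \cite{BFPR}, and those of minimal rank are studied
in \cite{BPR}. The study of $\sigma$ on subanalytic strata of $\Delta^\perp$
comes from these works, and the use of subanalytic isotropic sets to prove
statements of Sard type is familiar from \cite[Chapter VIII]{KS}. Among Carnot
groups, the conjecture is known in step at most three \cite{LMOPV} and for
filiform groups \cite{BNV}. The closest earlier work is that of Le Donne,
Lerario, Nalon, Paddeu and Rizzi \cite{LLNPR}, who prove the Sard property for
polarizations of rank two in metabelian Lie groups. Here the rank is arbitrary,
no group structure is needed, and $(H_2)$ goes beyond the metabelian class.

Finally, Lerario, Rizzi and Tiberio \cite{LRT}, and then Wang and Zelenko
\cite{WZ}, constructed smooth distributions of rank two whose end-point mapping
has no regular value. For a general smooth distribution, the end-points of
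trajectories with a Goh lift can therefore have positive measure.

\subsection{End-points of abnormal minimizers}

\begin{thrm}\label{main}
Let $\Delta$ be a bracket generating analytic distribution on $M$, endowed with
a complete smooth metric $g$.
\begin{enumerate}
\item Under $(H_2)$, the set $\Abn(x_0)$ has Hausdorff dimension at most
$n-\frac12$ for every $x_0$. In particular the minimizing Sard conjecture
holds.
\item Under $(H_1)$, and if $g$ is analytic, $\Abn(x_0)$ is thin of codimension
$2$ for every $x_0$, and of codimension $3$ for almost every $x_0$.
\item For every left-invariant sub-Riemannian structure on a metabelian Lie
group, $\Abn(x_0)$ is thin of codimension $3$ for every $x_0$.
\end{enumerate}
\end{thrm}

\begin{rmrk}
The codimensions in (2) and (3) are optimal. For the flat Martinet structure on
$\R^3$, with $x_0$ on the Martinet surface, $\Abn(x_0)$ is a line \cite{ABCK}.
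It is also a line in the Engel group, which has dimension four.
\end{rmrk}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The exponential mapping factors through $E$. Hence the end-point of a
trajectory which is both normal and abnormal is a critical value of $\exp$. As
$\exp$ is $C^\infty$, its critical values form a set of Hausdorff dimension at
most $n-1$, see \cite[3.4.3]{Fed}. By Theorem \ref{alternative}, the end-point
of a strictly abnormal minimizer either lies in a set of dimension at most
$n-\frac12$, or is reached by a trajectory with a flat lift. By Theorem
\ref{endpoints}, points of the last kind form a set of dimension at most $n-2$.

(2) Every strictly abnormal minimizer has a Goh lift, see \cite{AS99} or
\cite[Chapter 12]{ABB}. The initial and final covectors of Goh lifts form an
isotropic relation, as shown in the proof of Theorem \ref{endpoints}. In view
of Lemma \ref{relations}, it remains to prove the same for the abnormal lifts
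of normal trajectories. By composition, we need only consider normal
trajectories contained in a chart $U$ with an analytic orthonormal frame
$Y_1,\ldots,Y_m$.

Such a trajectory and its control $u$ depend analytically on its initial normal
covector $\xi$, which ranges over an open subset of $T^*U$. For
$\lambda_0\in T^*_{\pi(\xi)}U$, the solution $\lambda(t)$ of
$\dot\lambda=\sum u_i\vec h_{Y_i}(\lambda)$, $\lambda(0)=\lambda_0$, is
analytic in $(t,\xi,\lambda_0)$. By Lemma \ref{analytic}, the conditions
$\lambda(t)\in\Delta^\perp$, $t\in[0,1]$, define a countable union of analytic
submanifolds in the variables $(\xi,\lambda_0)$. Along a curve with parameter
$s$ in one of them, \eqref{char} gives
$$\partial_t\big(\Theta(\partial_s\lambda)\big)
=\partial_s\big(\Theta(\partial_t\lambda)\big)
+\sigma(\partial_t\lambda,\partial_s\lambda)=0 .$$
So the pull-back of $\Theta_1-\Theta_0$ by $(\lambda(0),\lambda(1))$ vanishes on
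each of these submanifolds, as required.

(3) Such a structure is analytic and complete, and it satisfies $(H_1)$ by
Example \ref{examples}. By (2) the conclusion holds for some $x_0$, hence for
all $x_0$ by left translation.
\end{proof}

\begin{rmrk}
We do not settle the conjecture for arbitrary analytic distributions, nor for
arbitrary Carnot groups. In these cases Theorem \ref{alternative} leaves only
the strictly abnormal minimizers with a flat lift. The symmetries serve only to
provide conserved quantities $\theta$ such that $\sigma$ vanishes on their
level sets in $\cF$.
\end{rmrk}

\subsection{Regularity of the distance and of the spheres}

\begin{crllr}
Assume $(H_2)$, let $g$ be smooth and complete, and let $x_0\in M$.
\begin{enumerate}
\item The distance from $x_0$ is smooth on an open set of full measure. Each
point of this set is reached by a unique minimizer, which is normal. In
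particular the image of the exponential mapping has full measure.
\item Every sphere $\{d=T\}$, $T>0$, is contained in a countable union of
Lipschitz images of $\R^{n-1}$.
\item If moreover $(H_1)$ holds and $g$ is analytic, then the distance and the
spheres are subanalytic outside a closed set which is thin of codimension $2$.
\end{enumerate}
\end{crllr}

\begin{proof}
(1) We use three general facts, see \cite[Chapters 11 and 12]{ABB}. The
function $d^2$ is locally Lipschitz outside $\Abn(x_0)$. A point at which it is
differentiable is reached by a unique minimizer, which is normal. If this point
is also a regular value of $\exp$, then $d^2$ is smooth near it. The claim now
follows from Theorem \ref{main} and the theorems of Rademacher and Sard.

(2) The points of the sphere reached by a normal minimizer lie in the image by
$\exp$ of the hypersurface $\{\sum h_{X_i}^2=T^2\}$ of $T_{x_0}^*M$. The other
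points are points of descent or are reached by a trajectory with a flat lift.
They are covered by Theorem \ref{alternative}(2) and Theorem \ref{endpoints}.

(3) For an analytic structure, the distance is subanalytic near every point
which is not in $\Abn(x_0)$, see \cite{A98}. We conclude by Theorem
\ref{main}(2).
\end{proof}

\begin{rmrk}
The exceptional set in (3) cannot be removed, since the Martinet sphere is not
subanalytic \cite{ABCK}. However, it has zero $(n-1)$-dimensional measure. Thus
for analytic metabelian structures the singularities created by abnormal
minimizers, of which \cite{T} describes the simplest, occupy a negligible part
of every sphere.
\end{rmrk}

\end{document}
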